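\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}
\newcommand{\one}{\mathbf 1}
\newcommand{\ii}{\mathrm i}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Likelihood inference beyond the diffusion matrix]{Likelihood Inference for Single Trajectories of Rough Differential Equations beyond the Diffusion Matrix}
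\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The quadratic variations of a solution to $dY=b(Y)dt+f(Y)d\mathbf B$ determine the diffusion matrix $ff^\top$. We ask how precisely the rest of the vector field $f$ can be estimated from $n$ observations of one trajectory on a fixed time interval. For Brownian noise it cannot be estimated consistently at all. For elliptic equations driven by fractional Brownian motion with $\frac14<H<\frac12$, we prove that the exact likelihood of parameters that leave $ff^\top$ unchanged is locally asymptotically mixed normal at the rate $n^{1/2-H}$. The score is asymptotically cubic in the increments. The Fisher information is a universal positive definite quadratic form in the derivative of the Le Jan--Watanabe connection, integrated along the trajectory. The noise may have more coordinates than the state, and the vector fields need not commute.

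We then compare two approximate likelihoods. The first is built from cubic variations, and its maximiser attains the information bound. The second is obtained by solving the discrete inverse problem with piecewise linear drivers. We show that it is not consistent: in an explicit three-dimensional model, and for every $H\in(\frac14,\frac12)$, its maximiser converges to the true parameter multiplied by a constant strictly between $0$ and $1$.
\end{abstract}

\maketitle

\section{Introduction}

We study the Rough Differential Equation (RDE)
\begin{equation}\label{eq:main}
dY_t=b_\theta(Y_t)\,dt+f_\theta(Y_t)\,d\mathbf B_t,\qquad Y_0=y_0\in\R^d,\quad 0\le t\le T,
\end{equation}
where $\mathbf B$ is the canonical lift \cite{CQ,FV} of an $m$-dimensional fractional Brownian motion (fBm) with known Hurst parameter $H\in(\frac14,\frac12)$. One trajectory is observed at the times $t_i=i\delta$, $0\le i\le n$, where $T=n\delta$ is fixed and $\delta\to0$. We write $P^\delta_\theta$ for the law of the observations and
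\[\beta=\tfrac12-H.\]

The question of what such data reveal about the vector field motivates the work of Morrish, Papamarkou, Papavasiliou and Zhao \cite{MPPZ}. They solve a \emph{discrete inverse problem}, which asks for a piecewise linear driver whose response passes through the observations. Inserting that driver into the Gaussian density of the noise gives the approximate likelihood of Papavasiliou and Taylor \cite{PT}. It is proposed in \cite{PT} to split this likelihood into terms of different orders in $\delta$, each of which determines part of the parameter; see \cite{ABP} for a review. To assess the method, one needs to know which orders occur in the \emph{exact} likelihood and whether the approximation reproduces them.

The natural first quantity to estimate is the diffusion matrix $a=ff^\top$, which is recovered along the trajectory by scaled quadratic variations \cite{LN}. For elliptic equations with Brownian noise nothing more can be recovered, because two models with the same $a$ have equivalent laws. In that case Gobet \cite{Gobet} proved local asymptotic mixed normality (LAMN) for the parameters of $a$, at the rate $\sqrt n$. For fractional noise, the exact likelihood has been analysed for Gaussian observations \cite{BF} and for drift parameters under additive noise and long observation times \cite{LNT,Chiba}. These results do not concern the part of $f$ that $a$ leaves undetermined. When $m=d$, this part is an arbitrary field of orthogonal matrices, and it accounts for $d(d-1)/2$ of the $d^2$ functions that make up $f$.

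We determine the asymptotic theory for this part. It lives at the order $n^{1-2H}$ of the log-likelihood, between the order $n$ of the diffusion matrix and the order $1$ of the drift. Our main result, theorem \ref{thm:lamn}, says that if $f_\theta f_\theta^\top$ is elliptic and does not depend on $\theta$, then
\[
\log\frac{dP^\delta_{\theta+\delta^\beta h}}{dP^\delta_\theta}\longrightarrow h^\top\cI^{1/2}\mathcal N-\tfrac12h^\top\cI h,
\qquad h^\top\cI h=\int_0^TQ_H\big(h\cdot\partial_\theta\Gamma_\theta(Y_t)\big)dt .
\]
Here $\mathcal N$ is an independent standard normal vector, $\Gamma_\theta$ is the tensor $(\partial_yf_\theta)f_\theta^\top$ in normalised coordinates, and $Q_H$ is a positive definite quadratic form that depends only on $H$ and $d$.

In section \ref{sec:framework}, we state the assumptions and collect the estimates that we need. In section \ref{sec:cubic}, we study weighted cubic variations of the observations. They are analysed by Malliavin calculus, in the spirit of \cite{NNT}; see \cite{LT} for limit theorems with controlled weights.

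In section \ref{sec:exact}, we prove the main result. As in \cite{Gobet}, we write the score as the conditional expectation of a divergence, which amounts to solving a linearised discrete inverse problem. Two difficulties arise. There is no Markov property, so the observation intervals cannot be treated separately. Moreover, the natural solution has norm of order $\sqrt n$, far larger than the score, so the score has to be read off after a cancellation. The cancellation comes from the fact that infinitesimal rotations have no Gaussian divergence, an idea familiar from analysis on path space \cite{CM}.

In section \ref{sec:approx}, we turn to likelihoods that can be computed. Theorem \ref{thm:efficient} gives one whose maximiser is efficient. Theorem \ref{thm:linear} shows that the piecewise linear likelihood of \cite{PT,MPPZ} can have the wrong term of order $n^{1-2H}$, so that its maximiser converges to the wrong value.

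\subsection{Notation}
\begin{itemize}
\item We take $B$ to be two-sided. Its Hilbert space of integrands is $\cH=\cH_0\otimes\R^m$, and $(e_\mu)$ is the standard basis of $\R^m$. We write $D$ for the Malliavin derivative, $\dv$ for its adjoint and $\|\cdot\|_{k,q}$ for the Sobolev norms \cite{Nualart}. The iterated divergence $\dv^k$ depends only on the symmetrisation of its argument. On deterministic kernels it is the multiple Wiener integral.
\item For a random variable with values in a Hilbert space, $Z=O(\epsilon)$ means that $\|Z\|_{k,q}\le C_{k,q}\epsilon$ for all $k,q$, uniformly in $\delta$, $\theta$ and any time index. We use $o(\epsilon)$ in the same way. A sequence is $O(\epsilon)$ \emph{on average} if $\delta\sum_i\|Z_i\|_{k,q}^2\le C_{k,q}\epsilon^2$. The symbols $O_P$ and $o_P$ refer to convergence in probability.
\item A \emph{weight} is a smooth function $c(\theta,y)$ whose derivatives of all orders grow at most polynomially in $y$, uniformly in $\theta$. We put $c_i=c(\theta,Y_{t_i})$. We write $F_\mu c$ for the derivative of $c$ along the column $f_\mu$ of $f$.
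\item The intervals $I_i=[t_i,t_{i+1}]$, $i\in\Z$, are called \emph{cells}. Kernels $g$ and functionals $G$ of the noise are specified for $\delta=1$. Then $g_i$ and $G_i$ denote their images under the isometry $\varphi\mapsto\delta^{-H}\varphi((\cdot-t_i)/\delta)$ of $\cH$. A kernel is \emph{local} if it has bounded support. We set $\chi_i=\delta^{-H}\one_{I_i}$ and $\xi_i=\delta^{-H}(B_{t_{i+1}}-B_{t_i})$.
\end{itemize}

\section{General framework}\label{sec:framework}

Let $\cU\subset\R^p$ be bounded, open and convex. We make the following assumptions throughout, for $\theta$ in a neighbourhood of $\bar\cU$.
\begin{itemize}
\item[(A1)] The coefficients $b$ and $f$ are weights. Together with their $y$-derivatives of all orders, they are bounded uniformly in $\theta$.
\item[(A2)] The matrix $a=f_\theta f_\theta^\top$ does not depend on $\theta$ and is uniformly positive definite.
\end{itemize}
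Thus $m\ge d$, and the under-determined case $m>d$ is included. We often omit $\theta$, and we set
\[\sigma=a^{-1/2}f,\qquad f^+=f^\top a^{-1},\qquad P=f^+f=\sigma^\top\sigma .\]

\begin{definition}[Connection tensor]
For $1\le i,j,k\le d$, let
\[
\Gamma_\theta^{ijk}=\sum_{\mu,\nu}(a^{-1/2}F_\mu f_\nu)^i\sigma^j_\mu\sigma^k_\nu
=\sum_l(a^{1/2})^{jl}\big(a^{-1/2}(\partial_lf_\theta)f_\theta^\top a^{-1/2}\big)^{ik}.
\]
Let $\cA$ be the space of tensors $V\in(\R^d)^{\otimes3}$ with $V^{ijk}=-V^{kji}$.
\end{definition}

Up to sign and normalisation, $\Gamma_\theta$ lists the Christoffel symbols of the Le Jan--Watanabe connection of $f_\theta$ \cite{ELL}. Since $(\partial_lf)f^\top+f(\partial_lf)^\top=\partial_la$, the tensors $\Gamma_\theta-\Gamma_{\theta'}$ and $\partial_\theta\Gamma_\theta$ take values in $\cA$. If $m=d$, then $f_{\theta'}=f_\theta O$ for a field $O$ of orthogonal matrices, and $\Gamma_\theta\equiv\Gamma_{\theta'}$ exactly when $O$ is constant. A constant $O$ can be absorbed into $B$, so in this case $a$ and $\Gamma$ describe everything about $f$ that affects the law of $Y$.

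\begin{example}[Rotating frame]\label{ex:rot}
Let $m=d=3$, $y_0=0$ and
\[
d(Y^1+\ii Y^2)=e^{\ii\theta Y^3}d(B^1+\ii B^2),\qquad dY^3=dB^3 .
\]
Then $a$ is the identity, and $\Gamma_\theta=\theta V$ for a constant non-zero $V\in\cA$.
\end{example}

\subsection{Estimates on the noise}

Since $\frac14<H<\frac12$, we can fix an exponent $\eta$ with
\begin{equation}\label{eq:eta}
\beta<\eta<\min(H,2\beta).
\end{equation}
In particular $H+\eta>\frac12$, so that $n\delta^{H+\eta}=o(\sqrt n)$. Put $R(x)=H\operatorname{sgn}(x)|x|^{2H-1}$ and $\nu(x)=-R'(x)=H(1-2H)|x|^{2H-2}$. The space $\cH_0$ is the homogeneous Sobolev space of order $\beta$, and
\begin{gather}
\|\varphi\|^2=\tfrac12\iint\nu(u-v)|\varphi_u-\varphi_v|^2du\,dv,\qquad\|\varphi\|_{L^{1/H}}\lesssim\|\varphi\|,\label{eq:norm}\\
\ip{\varphi}{\one_{[s,t]}}=\int\varphi_v\big(R(v-s)-R(v-t)\big)dv.\label{eq:ind}
\end{gather}
We record three consequences of \eqref{eq:norm}. They also hold for functions with values in a Hilbert space.
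\begin{itemize}
\item[(N1)] If $\varphi$ and $\psi$ have disjoint supports, then $\ip\varphi\psi=-\iint\nu(u-v)\varphi_u\psi_v$. If they are supported in $I_i$ and $I_j$, then $|\ip\varphi\psi|\lesssim(1+|i-j|)^{-1-2\beta}\|\varphi\|\|\psi\|$.
\item[(N2)] If almost every point lies in the supports of at most $K$ of the functions $\varphi^j$, then $\|\sum_j\varphi^j\|^2\le2K\sum_j\|\varphi^j\|^2$. Indeed, at most $2K$ terms contribute at each $(u,v)$.
\item[(N3)] If $\psi_v=O(\epsilon)$ and $\psi_u-\psi_v=O(\epsilon\delta^{-H}|u-v|^H)$ on an interval $I$ of length $\lesssim\delta$, then $\psi\one_I=O(\epsilon\delta^H)$ in $\cH_0$. This uses $4H-2>-1$.
\end{itemize}

Let $\rho_k=\ip{\chi_0}{\chi_k}$. The spectral density of the increments is
\[
s(\lambda)=\sum_k\rho_ke^{\ii k\lambda}=C_H(1-\cos\lambda)\sum_{k\in\Z}|\lambda+2\pi k|^{-1-2H}.
\]
It is smooth and positive on the circle away from $0$. On $[-\pi,\pi]$ it satisfies $s\asymp|\lambda|^{2\beta}$ and $|s^{(k)}|\lesssim|\lambda|^{2\beta-k}$. The map $\chi_j\mapsto e^{\ii j\lambda}$ identifies the closed span of the $\chi_j$ with $L^2(s\,d\lambda/2\pi)$. As $1/s$ is integrable, the functions $e^{\ii j\lambda}/s$ define elements $\chi_j^*$ with $\ip{\chi^*_j}{\chi_k}=\one_{j=k}$. Let $\rho^*_k$ be the Fourier coefficients of $1/s$, and let $\Pi$ be the orthogonal projection onto the span.

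\begin{lemma}\label{lem:dual}
We have $|\rho_k^*|\lesssim(1+|k|)^{-2H}$. If $\varphi\in\cH_0$ is supported in $I_i$, then
\[
|\ip{\varphi}{\chi^*_j}|\lesssim(1+|i-j|)^{-1-2\beta}\|\varphi\|,\qquad\Pi\varphi=\sum_j\ip\varphi{\chi^*_j}\chi_j .
\]
\end{lemma}

\begin{proof}
Suppose that a function on the circle is smooth away from $0$ and that its $k$th derivative is $\lesssim|\lambda|^{\alpha-k}$ for all $k$, where $\alpha>-1$. A dyadic decomposition and integration by parts show that its Fourier coefficients are $\lesssim(1+|j|)^{-1-\alpha}$. This applies to $1/s$ with $\alpha=-2\beta$, which gives the first claim. It also applies to $(1-e^{\pm\ii\lambda})/s$ with $\alpha=2H>2\beta$.

Take $\delta=1$ and $i=0$. After subtracting a multiple of $\chi_0$, we may assume $\int\varphi=0$. By \eqref{eq:ind}, $\ip\varphi{\chi_k}=\psi_k-\psi_{k+1}$, where $\psi_k=\int\varphi_vR(v-k)dv$ satisfies $|\psi_k|\lesssim(1+|k|)^{-1-2\beta}\|\varphi\|$. The function representing $\Pi\varphi$ is $s^{-1}\sum_k\ip\varphi{\chi_k}e^{\ii k\lambda}$, and its Fourier coefficients are the $\ip\varphi{\chi_j^*}$. They are therefore the convolution of two sequences that decay like $|k|^{-1-2\beta}$.
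\end{proof}

\subsection{Estimates on the solution}

Let $J$ be the Jacobian of the flow of \eqref{eq:main}. We use the following standard facts. The variables $Y_t$, $J_t^{\pm1}$ and $\partial_\theta Y_t$ are $O(1)$, their suprema over $t$ have moments of all orders, and
\begin{equation}\label{eq:duhamel}
DY_t=J_tJ^{-1}f(Y)\one_{[0,t]},\qquad
\partial_\theta Y_t=J_t\int_0^tJ_v^{-1}\big(\partial_\theta f(Y_v)d\mathbf B_v+\partial_\theta b(Y_v)dv\big).
\end{equation}
Smooth functions of these processes with derivatives of polynomial growth, and their rough integrals, have Euler expansions on $[s,t]$ in the iterated integrals of $B$. The remainder after level $N\in\{0,1,2\}$ is
\begin{equation}\label{eq:euler}
O\big(|t-s|^{(N+1)H}+|t-s|\big).
\end{equation}

For the $L^q$ norms, these facts follow from \cite[Chapters 10, 11 and 20]{FV}, the integrability of the Jacobian \cite{CLL} and the scaling of $\|\mathbf B\|_{p\text{-var},[s,t]}$. The Sobolev norms are reduced to $L^q$ norms by the method of \cite{Inahama}. Namely, if $B'$ is an independent copy of $B$, then $\|D^kZ\|$ is bounded by the $L^2$ norm in $B'$ of $\partial_\epsilon^kZ(B+\epsilon B')|_{\epsilon=0}$. The $\epsilon$-derivatives of the solution solve a triangular system of linear RDEs and have all moments. The $\epsilon$-derivative of an Euler remainder is an Euler remainder for that system.

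\begin{lemma}\label{lem:trace}
Let $c$ be a weight, and let $\varphi=O(1)$ be a possibly random element of $\cH$.
\begin{itemize}
\item[(a)] If $\varphi$ is supported in a bounded number of cells, wherever they lie, then $\ip{Dc_i}\varphi=O(\delta^H)$. The same holds for the contraction in one variable of a tensor with such a support in that variable.
\item[(b)] If $\varphi$ is specified for $\delta=1$ and supported in $[-K,K]$, then
\[
\ip{Dc_i}{\varphi_i}=-\delta^H\sum_\mu(F_\mu c)_i\Big(\int\varphi^\mu R\Big)_i+O\big(\delta^{H+\eta}+\delta^H(1+i)^{-2\beta}\big).
\]
The error is $O(\delta^{H+\eta})$ on average.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{eq:duhamel}, $Dc_i=\psi\one_{[0,t_i]}$, where $\psi_v=O(1)$, $\psi_u-\psi_v=O(|u-v|^H)$ and $\psi^\mu_{t_i}=(F_\mu c)_i$.

For (a), split $Dc_i$ into its restriction to the $\delta$-neighbourhood of the given cells and the rest. The first part is $O(\delta^H)$ in $\cH$ by (N3). By (N1), the second contributes at most $\delta^{2H-1}\|\varphi\|_{L^1}$ times a factor $O(1)$, and $\|\varphi\|_{L^1}\lesssim\delta^{1-H}\|\varphi\|$.

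For (b), split $(\psi-\psi_{t_i})\one_{[0,t_i]}$ in the same way. The near part contributes $O(\delta^{2H})$. The far part contributes $O(\delta^{1-H}\int_\delta^\infty x^{\eta+2H-2}dx)=O(\delta^{H+\eta})$. The contribution of $\psi_{t_i}\one_{[0,t_i]}$ is given by \eqref{eq:ind}. Finally, $\delta\sum_{i<n}(1+i)^{-4\beta}\lesssim\delta^{4\beta}$ because $4\beta<1$.
\end{proof}

\section{Cubic Variations}\label{sec:cubic}

We start with weighted sums of multiple integrals.

\begin{lemma}\label{lem:sums}
Let $c$ be a weight and let $g\in\cH^{\otimes k}$, $k\ge1$.
\begin{itemize}
\item[(a)] Suppose that one variable of $g$ is supported in $K$ cells. If $Z_i=O(\epsilon)$, then $\dv^k(\sum_{i<n}Z_ig_i)=O(\epsilon\sqrt{Kn}\,\|g\|)$.
\item[(b)] Suppose that every variable of $g$ is supported in a bounded number of cells. Then $\dv^k(c_ig_i)=c_i\dv^kg_i+O(\delta^H\|g\|)$, and $\sum_{i<n}c_i\dv^kg_i=O(n\delta^H\|g\|)$.
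\item[(c)] If $g$ is local and $k=3$, then $\sum_{i<n}c_i\dv^3g_i=\dv^3(\sum_{i<n}c_ig_i)+o(\sqrt n)$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) follows from (N2) and the continuity of the divergence on the Sobolev spaces \cite[Proposition 1.5.7]{Nualart}. For (b), apply $\dv(cv)=c\dv v-\ip{Dc}v$ and lemma \ref{lem:trace}(a) $k$ times. Then sum, using (a) and $\sqrt n\lesssim n\delta^H$.

For (c), the same argument gives $\dv^2(c_ig_i)=c_i\dv^2g_i+O(\delta^H)$ in $\cH$, with an error supported near $t_i$. By (N2),
\[
\dv^3\sum_ic_ig_i=\sum_ic_i\dv^3g_i-\sum_i\ip{Dc_i}{\dv^2g_i}+O(\delta^H\sqrt n).
\]
By lemma \ref{lem:trace}(b), the last sum equals $\delta^H\sum_{\mu,i}(F_\mu c)_iG^\mu_i+O(n\delta^{H+\eta})$, where each $G^\mu$ is a double integral of a local kernel. By (b), this is $O(n\delta^{2H}+n\delta^{H+\eta})=o(\sqrt n)$.
\end{proof}

Let $\cK_K$ be the space of real arrays $\kappa(u,l)$ indexed by $u\in\{0,\dots,K-1\}^3$ and $l\in\{1,\dots,d\}^3$. To $\kappa\in\cK_K$ we attach the cubic polynomial
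\[
W_\kappa(x)=\sum_{u,l}\kappa(u,l)\,{:}x^{l_1}_{u_1}x^{l_2}_{u_2}x^{l_3}_{u_3}{:}\,,\qquad x_0,\dots,x_{K-1}\in\R^d.
\]
The Wick product is taken with respect to the law of a $d$-dimensional fractional Gaussian noise $\zeta$, whose covariance is $\rho_{u-u'}\one_{l=l'}$. The long-run variance
\[
\|\kappa\|_*^2=\sum_{j\in\Z}\E\big[W_\kappa(\zeta)W_\kappa(\zeta_{j+\cdot})\big]
\]
defines a seminorm on $\bigcup_K\cK_K$, with bilinear form $\ip\cdot\cdot_*$.

For a scalar fBm, put $r_u(v)=\E[B_v(B_{u+1}-B_u)]$. For $V\in(\R^d)^{\otimes3}$, define the array
\begin{equation}\label{eq:M}
M[V](u,l)=\sum_{\pi\in S_3}V^{l_{\pi1}l_{\pi2}l_{\pi3}}\int_{u_{\pi1}}^{u_{\pi1}+1}r_{u_{\pi2}}\,dr_{u_{\pi3}},
\end{equation}
and write $M[V]\cdot\kappa=\sum_{u,l}M[V](u,l)\kappa(u,l)$.

\begin{definition}[Centred cubic variation]
Let $x^{(i)}_u=\delta^{-H}a^{-1/2}(Y_{t_i})(Y_{t_{i+u+1}}-Y_{t_{i+u}})$. For a weight $\kappa$ with values in $\cK_K$, set
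\[
S^\theta(\kappa)=\delta^{1/2}\sum_{i=0}^{n-K}\Big(W_{\kappa(Y_{t_i})}(x^{(i)})-\delta^H\big(M[\Gamma_\theta]\cdot\kappa\big)(Y_{t_i})\Big).
\]
\end{definition}

This is a smooth function of the observations. For a fixed function $\kappa$ of $y$, it satisfies
\begin{equation}\label{eq:shift}
S^\theta(\kappa)=S^{\theta'}(\kappa)+\delta^{1-\beta}\sum_i\big(M[\Gamma_{\theta'}-\Gamma_\theta]\cdot\kappa\big)(Y_{t_i}).
\end{equation}
There are finitely many weights $c^r$ and local kernels $g^r$ such that
\[W_{\kappa(Y_{t_i})}\big(\sigma(Y_{t_i})\xi_{i+\cdot}\big)=\sum_rc^r_i\dv^3g^r_i,\]
because $\sigma\sigma^\top$ is the identity. Here each $g^r$ is a product of three functions $\chi_ue_\mu$.

\begin{proposition}\label{prop:clt}
If $Y$ solves \eqref{eq:main} with parameter $\theta$, then
\begin{equation}\label{eq:Sdiv}
S^\theta(\kappa)=\delta^{1/2}\sum_r\dv^3\Big(\sum_ic_i^rg_i^r\Big)+o(1)=O(1).
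\end{equation}
If $\theta_\delta\to\theta$ and the data are generated with $\theta_\delta$, then $S^{\theta_\delta}(\kappa)$ converges stably, with all moments, to a centred mixed normal variable with conditional variance $\int_0^T\|\kappa(Y_t)\|_*^2dt$.
\end{proposition}

\begin{proof}
By \eqref{eq:euler},
\[
x_u^{(i)}=\sigma(Y_{t_i})\xi_{i+u}+\delta^H\sum_{\mu,\nu}(a^{-1/2}F_\mu f_\nu)(Y_{t_i})\Big(\int_u^{u+1}B^\mu dB^\nu\Big)_i+O(\delta^{2H}+\delta^{1-H}).
\]
Insert this into $W_\kappa$. The remainders sum to $o(\sqrt n)$. The term of order $\delta^H$ is a weighted sum of functionals with finite chaos expansions and local kernels. By lemma \ref{lem:sums}(b), replacing these functionals by their means costs $O(n\delta^{2H})=o(\sqrt n)$. The derivative of a Wick cube is a Wick square, and
\[
\E\Big[\int_{u_1}^{u_1+1}\!B^\mu dB^\nu\ {:}\xi^{\mu'}_{u_2}\xi^{\nu'}_{u_3}{:}\Big]
=\one_{\mu=\mu',\nu=\nu'}\int_{u_1}^{u_1+1}\!r_{u_2}dr_{u_3}+\one_{\mu=\nu',\nu=\mu'}\int_{u_1}^{u_1+1}\!r_{u_3}dr_{u_2}.
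\]
The latter is Wick's formula, applied to the piecewise linear approximations of $B$. The means therefore add up to $M[\Gamma_\theta]\cdot\kappa$. Now lemma \ref{lem:sums}(c) and (a) give \eqref{eq:Sdiv}.

By lemma \ref{lem:sums}(a), we can replace $\theta_\delta$ by $\theta$ on the right of \eqref{eq:Sdiv}. For the same reason, freezing the weights on time blocks of a fixed length $\ell$ costs $O(\ell^H)$. Let $c$ be a frozen weight and let $g_\delta=\delta^{1/2}\sum_ig_i$, summed over its block. Then
\[
c\dv^3g_\delta=\dv^3(cg_\delta)+3\dv^2\ip{Dc}{g_\delta}+3\dv\ip{D^2c}{g_\delta}+\ip{D^3c}{g_\delta},
\]
where we take $g$ symmetric. By (N2) and its dual, $g_\delta$ is bounded in $\cH^{\otimes3}$ and has norm $\lesssim\delta^{1/2}$ as an operator from $\cH$ to $\cH^{\otimes2}$. So the two middle terms tend to $0$. So does the last, because $g_\delta\to0$ weakly.

Since $\sum_k|\rho_k|<\infty$, the Breuer--Major and Peccati--Tudor theorems \cite[Chapters 6 and 7]{NP} apply to the variables $\dv^3g_\delta$. They converge, jointly with $B$, to Gaussian variables that are independent of $B$ and independent between blocks. Their covariances are $\ell$ times the long-run covariances. Letting $\ell\to0$ gives the stable limit. Moments converge by \eqref{eq:Sdiv}.
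\end{proof}

By \eqref{eq:shift}, a change of order $\delta^\beta$ in $\theta$ moves $S^\theta(\kappa)$ by an amount of order one. The next lemma shows that no change of $\Gamma$ escapes these statistics.

\begin{lemma}\label{lem:inj}
The map $M$ is injective on $\cA$.
\end{lemma}

\begin{proof}
Let $V\in\cA$ satisfy $M[V]=0$. Fix $l$ and write $V_{123}=V^{l_1l_2l_3}$, and similarly for other orders. Adding a constant to $r_{u_2}$ changes $\int_{u_1}^{u_1+1}r_{u_2}dr_{u_3}$ by a multiple of $\rho_{u_1-u_3}$. This cancels in \eqref{eq:M}, because $V_{321}=-V_{123}$. We may thus replace $r_u(v)$ by $\int_u^{u+1}R(v-w)dw$.

Take $u=Lv$, where $v$ has distinct non-negative integer coordinates. Multiplying by $L^{3-4H}$ and letting $L\to\infty$ gives
\[
\sum_{\pi\in S_3}V_{\pi1\,\pi2\,\pi3}\,R(v_{\pi1}-v_{\pi2})R'(v_{\pi1}-v_{\pi3})=0 .
\]
By homogeneity, translation invariance and continuity, this holds for all distinct real $v_1,v_2,v_3$. Take $v_1-v_2=1$ and $v_1-v_3=x\downarrow0$, and divide by $R(x)R'(1)$. Since $R(x)\to\infty$ and $xR'(x)=(2H-1)R(x)$, we get
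\[(1-2H)V_{123}+V_{231}+V_{312}=0.\]
The same holds after cyclic permutations of $l$. Adding the three identities shows that $V_{123}+V_{231}+V_{312}=0$. Hence $2HV_{123}=0$.
\end{proof}

\section{The Exact Likelihood}\label{sec:exact}

We now show that cubic variations carry all the information. A dot denotes the derivative in a fixed direction of the parameter space, and $\cY$ is the $\sigma$-field of the observations.

\subsection{Linearised calibration}

Define the $m\times m$ matrix
\[\Omega=f^+\dot f-(\mathrm{Id}-P)\dot f^\top(f^+)^\top .\]
Then $f\Omega=\dot f$. By (A2), $\Omega+\Omega^\top=f^+(\dot ff^\top+f\dot f^\top)(f^+)^\top=0$. For $0\le i<n$, $v\in I_i$ and $\vartheta\in\cH$, put $N_i(v)=J_{t_i}J_v^{-1}f(Y_v)$ and
\[
(A\vartheta)_i=\ip{N_i\one_{I_i}}\vartheta\in\R^d,\qquad
z_i=\int_{I_i}N_i(v)\Omega(Y_v)d\mathbf B_v+\int_{I_i}J_{t_i}J_v^{-1}\dot b(Y_v)dv .
\]
By \eqref{eq:duhamel}, the equation $A\vartheta=z$ says that $\ip{DY_{t_k}}\vartheta=\dot Y_{t_k}$ for all $k$. It is the linearised discrete inverse problem: it asks for a perturbation of the noise that moves the observations in the same way as the perturbation of $\theta$. For any Malliavin smooth solution $\vartheta$, integration by parts gives
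\begin{equation}\label{eq:score}
\frac d{d\theta}\E_\theta\Phi=\E_\theta[\Phi\,\dot\ell_\theta],\qquad\dot\ell_\theta:=\E[\dv\vartheta\mid\cY],
\end{equation}
for every smooth function $\Phi$ of the observations with derivatives of polynomial growth. Thus $\dot\ell_\theta$ is the exact score. In the same way, $Av=0$ implies $\E[\dv v\mid\cY]=0$.

\begin{lemma}\label{lem:cover}
If $w=(w_i)_{i<n}$ is $O(\epsilon)$ on average, then $A\vartheta=w$ has a solution $\vartheta=O(\epsilon/\delta)$. Consequently, if $v$ is Malliavin smooth and $Av$ is $O(\epsilon)$ on average, then
\[\|\E[\dv v\mid\cY]\|_{L^2}\lesssim\epsilon/\delta .\]
\end{lemma}

\begin{proof}
The matrices $E_i=\delta^{-1}\int_{I_i}N_iN_i^\top dv$ are $O(1)$. So are their inverses, by (A2) and the moments of $\sup|J^{\pm1}|$. The function $\psi=\delta^{-1}\sum_iN_i^\top E_i^{-1}w_i\one_{I_i}$ is $O(\epsilon/\delta)$ in $L^2[0,T]$ and satisfies $\int_{I_i}N_i\psi=w_i$. The restriction map $\iota:\cH\to L^2[0,T]$ is bounded by \eqref{eq:norm}, so we can take $\vartheta=\iota^*\psi$. For the second claim, take $w=Av$, so that $A(v-\vartheta)=0$.
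\end{proof}

The score will have size $\delta^{-\beta}\asymp\delta^H\sqrt n$. By \eqref{eq:eta}, $\delta^{2H+\eta-1}=o(\delta^{-\beta})$. It is therefore enough to solve $A\vartheta=z$ up to an error that is $O(\delta^{2H+\eta})$ on average.

Let $\bar N_i$ and $\bar\Omega_i$ be the averages of $N_i$ and $\Omega(Y)$ over the two endpoints of $I_i$. Set
\[
\vartheta_0=\sum_{j=0}^{n-1}\alpha_j\chi_j^*,\qquad\alpha_j^\mu=\sum_\nu\dv\big(\bar\Omega_j^{\mu\nu}\chi_je_\nu\big).
\]

\begin{lemma}\label{lem:approx}
There are $\R^m$-valued weights $c^r$, taken from a finite set, and kernels $g^r\in\cH^{\otimes2}$, each supported in a product of two cells and with $\sum_r\|g^r\|<\infty$, such that
\[
\vartheta_1=\delta^H\sum_{j=0}^{n-1}\sum_r\dv^2(c_j^rg_j^r)\,\chi_j^*
\]
satisfies $A(\vartheta_0+\vartheta_1)=z+O(\delta^{2H+\eta})$ on average.
\end{lemma}

\begin{proof}
For $\delta=1$, let $\phi^\mu=(B^\mu-\frac12B^\mu_1)\one_{[0,1]}$ and $L^{\mu\nu}=\int\phi^\mu dB^\nu$. The variable $L^{\mu\nu}$ is a L\'evy area, so it is a double integral with kernel supported in $[0,1]^2$. By \eqref{eq:euler} and (N3), there are weights $C_{\mu\nu}$ and $C_\mu$ such that
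\begin{align}
z_i&=\delta^H\bar N_i\bar\Omega_i\xi_i+\delta^{2H}\sum_{\mu,\nu}(C_{\mu\nu})_iL_i^{\mu\nu}+O(\delta^{3H}+\delta),\label{eq:z}\\
(N_i-\bar N_i)\one_{I_i}&=\delta^{2H}\sum_\mu(C_\mu)_i\phi_i^\mu+O(\delta^{3H})\quad\text{in }\cH_0.\label{eq:N}
\end{align}
The coefficients depend only on $Y_{t_i}$ because $J_{t_i}J_v^{-1}$ is the identity at $v=t_i$. Both errors are $O(\delta^{2H+\eta})$.

We have $\alpha_j^\mu=(\bar\Omega_j\xi_j)^\mu-\sum_\nu\ip{D\bar\Omega_j^{\mu\nu}}{\chi_je_\nu}$. Apply lemma \ref{lem:trace}(b) at both endpoints of $I_j$. Since $\int_0^1R=-\int_{-1}^0R$, the two leading terms cancel up to $O(\delta^{2H})$. Thus $\alpha_j=\bar\Omega_j\xi_j+O(\delta^{H+\eta})$ on average. Lemma \ref{lem:trace}(a) also gives
\begin{equation}\label{eq:alpha}
\alpha_j=\Omega(Y_{t_i})\xi_j+O\big(\delta^\eta(1+|i-j|)^\eta\big).
\end{equation}
Now
\[
(A\vartheta_0)_i=\delta^H\bar N_i\alpha_i+\sum_{j=0}^{n-1}\ip{(N_i-\bar N_i)\one_{I_i}}{\chi_j^*}\alpha_j .
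\]
In the sum we insert \eqref{eq:N} and \eqref{eq:alpha}. By lemma \ref{lem:dual} and $\eta<2\beta$, the errors add up to $O(\delta^{2H+\eta})$. Extending the sum to all $j\in\Z$ costs $O(\delta^{2H}(1+\min(i,n-i))^{-2\beta})$. Hence, on average,
\[
(A\vartheta_0)_i=\delta^H\bar N_i\bar\Omega_i\xi_i+\delta^{2H}\sum_\mu(C_\mu\Omega)_iG_i^\mu+O(\delta^{2H+\eta}),\qquad G^\mu=\sum_{j\in\Z}\ip{\phi^\mu}{\chi^*_j}\xi_j .
\]

The time reflection $B_v\mapsto B_{1-v}-B_1$ preserves the law of $B$. It sends $\xi_j$ to $-\xi_{-j}$ and $\ip{\phi^\mu}{\chi_j^*}$ to $\ip{\phi^\mu}{\chi_{-j}^*}$. It thus sends $G^\mu$ to $-G^\mu$, and so $\E G^\mu=0$. We can therefore centre the series term by term. Its $j$th term becomes a double integral with a kernel supported in $[0,1]\times[j,j+1]$, and the norms of these kernels are summable by lemma \ref{lem:dual}.

Comparing with \eqref{eq:z} and multiplying the weights by $f^+$, we obtain $c^r$ and $g^r$ as in the statement such that, on average,
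\[
z_i-(A\vartheta_0)_i=\delta^{2H}f(Y_{t_i})\sum_rc_i^r\dv^2g_i^r+O(\delta^{2H+\eta}).
\]
Finally, $(N_i-f(Y_{t_i}))\one_{I_i}=O(\delta^{2H})$ by (N3). Lemmas \ref{lem:dual} and \ref{lem:sums}(b) then show that the main term on the right equals $(A\vartheta_1)_i+O(\delta^{3H})$.
\end{proof}

\subsection{Expansion of the score}

Call a random variable an \emph{elementary cubic sum} if it is a finite sum of terms $\delta^{1/2}\dv^3(\sum_{i<n}c_ig_i)$, where $c$ is a weight and
\[g=\varphi^1e_{\mu_1}\otimes\varphi^2e_{\mu_2}\otimes\varphi^3e_{\mu_3},\]
with each $\varphi^k$ supported in one cell. The number of terms, the weights and the kernels must not depend on $\delta$. The next lemma contains the cancellation mentioned in the introduction.

\begin{lemma}\label{lem:cancel}
For each $\epsilon>0$ there is an elementary cubic sum $Z$ such that
\[\limsup_{\delta\to0}\sup_\theta\|\delta^\beta\dv(\vartheta_0+\vartheta_1)-Z\|_{L^2}\le\epsilon .\]
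\end{lemma}

\begin{proof}
Kernels of the above form span a dense subspace of $\cH^{\otimes3}$. This remains true if one variable is restricted to finitely many cells. By lemma \ref{lem:sums}(a), it is therefore enough to approximate by sums whose kernels have bounded support in \emph{one} variable. For $\vartheta_1$, the kernels are $g^r\otimes\chi^*_0e_\mu$, and we simply truncate the series in $r$.

For $\vartheta_0$, we symmetrise and use $\Omega^\top=-\Omega$ to get
\[
\dv\vartheta_0=\tfrac12\sum_{\mu,\nu}\dv^2\Big(\sum_j\bar\Omega_j^{\mu\nu}\,\Xi_j\,e_\mu\otimes e_\nu\Big),\qquad\Xi_j=\chi_j^*\otimes\chi_j-\chi_j\otimes\chi_j^* .
\]
For a finitely supported sequence $x$ with Fourier transform $\hat x$,
\[
\Big\|\sum_jx_j\Xi_j\Big\|^2=\int_{-\pi}^\pi|\hat x(\omega)|^2w(\omega)\frac{d\omega}{2\pi},\qquad
w(\omega)=\int_{-\pi}^\pi\frac{(s(\lambda)-s(\lambda-\omega))^2}{s(\lambda)s(\lambda-\omega)}\frac{d\lambda}{2\pi}.
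\]
The region $|\lambda|\le2|\omega|$ contributes $\lesssim|\omega|$ to $w$, by scaling. Elsewhere the integrand is $\lesssim\omega^2/\lambda^2$. Thus $w(\omega)\lesssim|\omega|$, and
\begin{equation}\label{eq:half}
\Big\|\sum_jx_j\Xi_j\Big\|^2\lesssim\sum_{l\ge1}l^{-2}\sum_j|x_{j+l}-x_j|^2\lesssim\sum_j|x_j|^2 .
\end{equation}
This also holds for Hilbert-valued sequences, and hence for Malliavin derivatives.

Take $x_j=\bar\Omega_j^{\mu\nu}$ for $0\le j<n$ and $x_j=0$ otherwise. Let $x^K_j=K^{-1}\sum_{k=0}^{K-1}x_{j+k}$. In the norm $\|\cdot\|_{2,2}$,
\[
\sum_j\|x_{j+l}-x_j\|^2\lesssim n\delta^{2H}l^{2H},\qquad
\sum_j\|x^K_{j+l}-x^K_j\|^2\lesssim n\delta^{2H}\min(l^{2H},l^2K^{2H-2}).
\]
In the first bound, the boundary terms contribute $\min(l,n)\lesssim n(l\delta)^{2H}$. The second follows from the first and from $x^K_{j+1}-x_j^K=(x_{j+K}-x_j)/K$. By \eqref{eq:half}, the contribution of $x^K$ to $\delta^\beta\dv\vartheta_0$ is $\lesssim K^{-\beta}$ in $L^2$.

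Now fix $K$. By \eqref{eq:euler} and lemma \ref{lem:sums}(b), there is a local $\varphi\in\cH_0$ such that
\[
x_j-x_j^K=\delta^H\sum_{\mu'}\dv\big((F_{\mu'}\Omega^{\mu\nu})_j\,\varphi_je_{\mu'}\big)+O(\delta^{2H}),\qquad0\le j\le n-K.
\]
At most $2K$ other indices contribute, each by $O(1)$. The squared errors therefore sum to $\lesssim n\delta^{4H}+1=o(\delta^{-2\beta})$, and they are negligible by \eqref{eq:half}. The main term gives triple divergences with kernels $\varphi e_{\mu'}\otimes\Xi_0\,e_\mu\otimes e_\nu$. These have bounded support in the first variable.
\end{proof}

An elementary cubic sum still involves the noise between observation times and, if $m>d$, directions of the noise that do not act on $Y$. Conditioning on the observations removes both.

\begin{proposition}\label{prop:score}
For each $\epsilon>0$ there are $K$ and a weight $\kappa^\epsilon$ with values in $\cK_K$ such that
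\[\limsup_{\delta\to0}\sup_\theta\|\delta^\beta\dot\ell_\theta-S^\theta(\kappa^\epsilon)\|_{L^2(P^\delta_\theta)}\le\epsilon .\]
\end{proposition}

\begin{proof}
By lemmas \ref{lem:cover}, \ref{lem:approx} and \ref{lem:cancel}, it suffices to approximate $\E[Z\mid\cY]$ for an elementary cubic sum $Z$. In its $i$th summand, decompose each of the three factors as
\[
\varphi e_\mu=(\Pi\varphi)P_ie_\mu+(\varphi-\Pi\varphi)P_ie_\mu+\varphi(\mathrm{Id}-P_i)e_\mu,\qquad P_i=P(Y_{t_i}),
\]
and expand. The entries of $P$ are weights. By lemma \ref{lem:dual}, $\Pi\varphi$ is a series of functions supported in single cells, whose norms decay like $|j|^{-1-2\beta}$.

Consider a term that contains a factor of the second or third type, and apply the divergence in that variable last. The term is then $\delta^{1/2}\dv v$, with $v=\sum_iw_i\psi_i$ and $\R^m$-valued $w_i=O(1)$. Here $\psi=\varphi-\Pi\varphi$ for the second type and $\psi=\varphi$ for the third. We have
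\[
(Av)_j=\sum_i\ip{(N_j-f(Y_{t_j}))\one_{I_j}}{\psi_i}w_i+\delta^H\sum_i\ip{\chi_j}{\psi_i}f(Y_{t_j})w_i .
\]
The first sum is $O(\delta^{2H})$ by (N1) and (N3). For the second type, the second sum vanishes. For the third type, lemma \ref{lem:sums}(b) shows that $P_iw_i=O(\delta^H)$. Since $f=fP$, this gives $f(Y_{t_j})w_i=O(\delta^\eta(1+|i-j|)^\eta)$, and the second term is $O(\delta^{H+\eta})$ by (N1). In both cases lemma \ref{lem:cover} gives
\[\|\delta^{1/2}\E[\dv v\mid\cY]\|_{L^2}\lesssim\delta^{H+\eta-1/2}\longrightarrow0 .\]

It remains to treat the terms whose three factors are of the first type. By lemma \ref{lem:sums}(a), truncating the series for $\Pi\varphi^k$ causes an arbitrarily small error. By the same lemma, moving the time at which the weights are evaluated by a fixed number of cells, and discarding a fixed number of summands, costs $o(1)$. We may thus assume that the $i$th summand involves only $\chi_i,\dots,\chi_{i+K-1}$. Since $P=\sigma^\top\sigma$, the result has the form of the right side of \eqref{eq:Sdiv} for some weight $\kappa$. It therefore equals $S^\theta(\kappa)+o(1)$, and $S^\theta(\kappa)$ is $\cY$-measurable.
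\end{proof}

\subsection{Convergence of the likelihood ratio}

We can identify $\kappa^\epsilon$ by duality, without following the kernels through the proofs above.

\begin{definition}[Information form]
For $V\in\cA$, let
\[
Q_H(V)=\sup_KQ_{H,K}(V),\qquad Q_{H,K}(V)=\sup_{\kappa\in\cK_K}\big(2M[V]\cdot\kappa-\|\kappa\|_*^2\big).
\]
When $Q_{H,K}$ is finite on $\cA$, let $\kappa_K:\cA\to\cK_K$ be a linear choice of maximiser, so that
\begin{equation}\label{eq:riesz}
\ip{\kappa_K[V]}\kappa_*=M[V]\cdot\kappa\quad(\kappa\in\cK_K),\qquad Q_{H,K}(V)=\|\kappa_K[V]\|_*^2 .
\end{equation}
\end{definition}

Thus $\kappa_K$ is found by solving a finite linear system that depends only on $H$, $d$ and $K$.

\begin{proposition}\label{prop:info}
The function $Q_H$ is a finite, positive definite quadratic form on $\cA$, and
\[\lim_{K\to\infty}\limsup_{\delta\to0}\sup_\theta\big\|\delta^\beta\dot\ell_\theta-S^\theta(\kappa_K[\dot\Gamma_\theta])\big\|_{L^2(P_\theta^\delta)}=0 .\]
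\end{proposition}

\begin{proof}
Fix $\theta$ and a weight $\kappa(y)$ with values in some $\cK_K$. Write $[\kappa]^2=\E\int_0^T\|\kappa(Y_t)\|_*^2dt$, and let $\theta_s$ be the point at distance $s\delta^\beta$ from $\theta$ in the chosen direction. By \eqref{eq:shift} and proposition \ref{prop:clt},
\[
\E_{\theta_s}S^\theta(\kappa)-\E_\theta S^\theta(\kappa)\longrightarrow s\,\E\int_0^T(M[\dot\Gamma_\theta]\cdot\kappa)(Y_t)dt .
\]
By \eqref{eq:score}, the left side equals $\int_0^s\E_{\theta_u}[\delta^\beta\dot\ell_{\theta_u}S^\theta(\kappa)]du$. Here $\delta^\beta\dot\ell_{\theta_u}$ is bounded in $L^2$, and $S^\theta(\kappa)=S^{\theta_u}(\kappa)+O(u)$. Apply propositions \ref{prop:score} and \ref{prop:clt}, divide by $s$ and let $s\to0$. This gives
\begin{equation}\label{eq:dual}
\Big|\E\int_0^T\big(M[\dot\Gamma_\theta]\cdot\kappa-\ip{\kappa^\epsilon}\kappa_*\big)(Y_t)dt\Big|\le\epsilon[\kappa].
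\end{equation}

Take $\epsilon=1$ and $\kappa(y)=c(y)\kappa_0$, where $\kappa_0$ is a constant array and $c=M[\dot\Gamma_\theta]\cdot\kappa_0$. Then \eqref{eq:dual} gives $\E\int_0^Tc(Y_t)^2dt\le C\|\kappa_0\|_*^2$, with $C$ independent of $\kappa_0$ and $K$. The function $c$ lies in the finite-dimensional space spanned by the entries of $\dot\Gamma_\theta$. On that space, $\E\int c(Y_t)^2dt=0$ implies $c(y_0)=0$. Hence $|c(y_0)|\le C'\|\kappa_0\|_*$, that is, $Q_H(\dot\Gamma_\theta(y_0))<\infty$.

Every $V\in\cA$ arises in this way. Indeed, take $y_0=0$ and $f_\theta(y)=\exp(\theta\sum_j\sin(y^j)V^{\cdot j\cdot})$. So $Q_H$ is finite. It is a quadratic form, being the increasing limit of the forms $Q_{H,K}$. It is positive definite by lemma \ref{lem:inj}.

Finally, let $K$ be so large that $\kappa^\epsilon$ takes values in $\cK_K$, and put $\kappa=\kappa_K[\dot\Gamma_\theta]-\kappa^\epsilon$. By \eqref{eq:riesz} and \eqref{eq:dual}, $[\kappa]\le\epsilon$. By proposition \ref{prop:clt} and compactness, $\|S^\theta(\kappa)\|_{L^2}\to[\kappa]$ uniformly in $\theta$. The last claim now follows from proposition \ref{prop:score}.
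\end{proof}

Define the statistics $\Delta_\delta\in\R^p$ and $\cI_\delta\in\R^{p\times p}$ by
\[
h^\top\Delta_\delta=S^\theta\big(\kappa_K[h\cdot\partial_\theta\Gamma_\theta]\big),\qquad
h^\top\cI_\delta h=\delta\sum_{i=0}^{n-K}Q_{H,K}\big(h\cdot\partial_\theta\Gamma_\theta(Y_{t_i})\big).
\]
From now on, $K=K_\delta$ tends to infinity sufficiently slowly. The $L^2$ estimates above are uniform in $\theta$, so a diagonal argument provides one such sequence for all $\theta$. We can now prove the main result.

\begin{theorem}\label{thm:lamn}
Let $\frac14<H<\frac12$ and assume (A1) and (A2). For every $\theta\in\cU$ and $h\in\R^p$, under $P_\theta^\delta$,
\[
\log\frac{dP^\delta_{\theta+\delta^{1/2-H}h}}{dP_\theta^\delta}=h^\top\Delta_\delta-\tfrac12h^\top\cI_\delta h+o_P(1).
\]
Moreover, $\cI_\delta\to\cI(\theta)$ in probability and $\Delta_\delta\to\cI(\theta)^{1/2}\mathcal N$ stably, where $\mathcal N$ is a standard normal vector independent of $B$ and
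\[
h^\top\cI(\theta)h=\int_0^TQ_H\big(h\cdot\partial_\theta\Gamma_\theta(Y_t)\big)dt .
\]
The matrix $\cI(\theta)$ is invertible unless $h\cdot\partial_\theta\Gamma_\theta$ vanishes along the whole trajectory for some $h\ne0$. If that event has probability zero, the model is LAMN at $\theta$ with rate $n^{1/2-H}$.
\end{theorem}

\begin{proof}
By \eqref{eq:riesz}, $\|\kappa_{K'}[V]-\kappa_K[V]\|_*^2=Q_{H,K'}(V)-Q_{H,K}(V)$ for $K'\ge K$. The convergence of $(\Delta_\delta,\cI_\delta)$ and the claim about invertibility therefore follow from propositions \ref{prop:clt} and \ref{prop:info}.

Put $\theta_s=\theta+s\delta^\beta h$, $\Delta=h^\top\Delta_\delta$ and $\cI=h^\top\cI_\delta h$. Apply proposition \ref{prop:info} at $\theta_s$. By \eqref{eq:Sdiv}, replacing $\dot\Gamma_{\theta_s}$ by $\dot\Gamma_\theta$ in the cubic variation costs $o(1)$. Using \eqref{eq:shift} and \eqref{eq:riesz}, we obtain
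\[
\delta^\beta h\cdot\dot\ell_{\theta_s}=\Delta-s\cI+r_s,\qquad\sup_{0\le s\le1}\E_{\theta_s}|r_s|\to0 .
\]
Let $\Phi$ be a smooth function of the observations with $|\Phi|\le1$ and compact support in the open set $\mathcal O_L=\{|\Delta|+\cI<L\}$. By \eqref{eq:score},
\[
\Big|\frac d{ds}\E_{\theta_s}\big[\Phi e^{-s\Delta+s^2\cI/2}\big]\Big|=\Big|\E_{\theta_s}\big[\Phi e^{-s\Delta+s^2\cI/2}r_s\big]\Big|\le e^L\E_{\theta_s}|r_s| .
\]
Integrate over $s\in[0,1]$ and take the supremum over $\Phi$. This shows that the total variation of $e^{-\Delta+\cI/2}P^\delta_{\theta_1}-P^\delta_\theta$ on $\mathcal O_L$ tends to $0$. The pair $(\Delta,\cI)$ is tight under $P_\theta^\delta$, and $L$ is arbitrary. Hence $e^{-\Delta+\cI/2}\,dP^\delta_{\theta_1}/dP_\theta^\delta\to1$ in $P_\theta^\delta$-probability.
\end{proof}

\begin{remark}
The form $Q_H$ has a spectral expression. Let $d\lambda$ be the Haar probability measure on the torus $\{\lambda_1+\lambda_2+\lambda_3=0\bmod2\pi\}$. For symmetric $\kappa$ we have $\|\kappa\|_*^2=6\int|\hat\kappa|^2s(\lambda_1)s(\lambda_2)s(\lambda_3)d\lambda$. By duality, $M[V]$ is the array of Fourier coefficients of a function $\hat M[V]$, and
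\[
Q_H(V)=\frac16\int\frac{|\hat M[V](\lambda)|^2}{s(\lambda_1)s(\lambda_2)s(\lambda_3)}\,d\lambda .
\]
This is the analogue of Whittle's formula, with the bispectrum of the increments in place of their spectrum.
\end{remark}

\section{Approximate Likelihoods}\label{sec:approx}

The exact likelihood is not available in closed form. We compare two computable substitutes, writing $\theta_0\in\cU$ for the true parameter.

\subsection{Cubic approach}

Fix any reference point $\theta_*\in\cU$ and define
\[
\ell^{\rm cub}_\delta(\theta)=\delta^{-\beta}S^{\theta_*}\big(\kappa_K[\Gamma_\theta-\Gamma_{\theta_*}]\big)-\tfrac12\delta^{2H}\sum_{i=0}^{n-K}Q_{H,K}\big((\Gamma_\theta-\Gamma_{\theta_*})(Y_{t_i})\big).
\]
Evaluating this function requires neither the drift nor the solution of a differential equation.

\begin{theorem}\label{thm:efficient}
Suppose that, almost surely, $\cI(\theta_0)$ is invertible and $\int_0^T|\Gamma_\theta-\Gamma_{\theta_0}|^2(Y_t)dt>0$ for all $\theta\in\bar\cU\setminus\{\theta_0\}$. Then any measurable maximiser $\hat\theta_\delta$ of $\ell_\delta^{\rm cub}$ over $\bar\cU$ satisfies
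\[
\delta^{H-1/2}(\hat\theta_\delta-\theta_0)=\cI_\delta^{-1}\Delta_\delta+o_P(1)\longrightarrow\cI(\theta_0)^{-1/2}\mathcal N\quad\text{stably}.
\]
\end{theorem}

\begin{proof}
By \eqref{eq:shift} and \eqref{eq:riesz}, we have the exact identity
\[
\delta^{2\beta}\big(\ell^{\rm cub}_\delta(\theta)-\ell_\delta^{\rm cub}(\theta_0)\big)=\delta^\beta Z_\delta(\theta)-\tfrac12\delta\sum_iQ_{H,K}\big((\Gamma_\theta-\Gamma_{\theta_0})(Y_{t_i})\big),
\]
where $Z_\delta(\theta)=S^{\theta_0}(\kappa_K[\Gamma_\theta-\Gamma_{\theta_0}])$. Each $\theta$-derivative of $Z_\delta$ is again a centred cubic variation. By proposition \ref{prop:clt} and $Q_{H,K}\le Q_H$, the derivatives of order at most $p+2$ are bounded in $L^2$, uniformly in $\theta$. Sobolev's embedding gives $\|Z_\delta\|_{C^2(\bar\cU)}=O_P(1)$.

The right side of the identity thus converges uniformly, in probability, to
\[-\tfrac12\int_0^TQ_H\big((\Gamma_\theta-\Gamma_{\theta_0})(Y_t)\big)dt.\]
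This limit is continuous and is maximised only at $\theta_0$, so $\hat\theta_\delta\to\theta_0$ in probability. The gradient of the right side at $\theta_0$ is $\delta^\beta\Delta_\delta$. Its Hessian is $-\cI(\theta_0)+o_P(1)$ on the segment from $\theta_0$ to $\hat\theta_\delta$. Expanding the first order condition gives the result.
\end{proof}

By the convolution theorem for LAMN families \cite{Jeg} and theorem \ref{thm:lamn}, the limit law of any regular estimator is, given $\cI(\theta_0)$, the convolution of $N(0,\cI(\theta_0)^{-1})$ with another law. So $n^{1/2-H}$ is the optimal rate, and $\hat\theta_\delta$ is efficient.

\begin{remark}
Little depends on knowing $a$ exactly. Suppose that the coefficients depend smoothly on a further parameter $\alpha$, on which $a$ may depend, and that the bounds in (A1) and (A2) are uniform in $\alpha$. The derivatives of $\delta^{2\beta}\ell^{\rm cub}_\delta$ in $(\theta,\alpha)$ consist of Riemann sums and of $\delta^{1-H}$ times weighted sums of odd polynomials in the normalised increments. They are $O(1)$ by \eqref{eq:euler} and lemma \ref{lem:sums}(b). Hence the limit in theorem \ref{thm:efficient} is unchanged if $\alpha$ is replaced by an estimator with error $o_P(\delta^\beta)$. By the same lemma, weighted quadratic variations estimate the integrals $\int_0^T(ca)(Y_t)dt$ with error $O(\delta^H)$, and $H>\beta$.
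\end{remark}

\subsection{Piecewise linear approach}

The likelihood of \cite{PT,MPPZ} is the exact likelihood of the model in which $B$ is replaced by its piecewise linear interpolation on the observation grid. We analyse it in example \ref{ex:rot}, where theorems \ref{thm:lamn} and \ref{thm:efficient} apply with $\cI=TQ_H(V)>0$.

Write $w=Y^3$, and let $\bar w_j$ be the average of $w$ over the endpoints of $I_j$. Let $y_j$ be $\delta^{-H}$ times the increment of $Y^1+\ii Y^2$ over $I_j$. The discrete inverse problem can be solved explicitly. The third coordinate of the driver interpolates $w$. The normalised complex increment of the first two is $y_j/\omega_j$, where
\[
\omega_j(\theta)=e^{\ii\theta\bar w_j}\operatorname{sinc}\big(\tfrac12\theta(w_{t_{j+1}}-w_{t_j})\big),\qquad\operatorname{sinc}x=\frac{\sin x}x .
\]
For small $\delta$ all these sinc factors are positive, and the Jacobian of the $j$th step is $|\omega_j|^2$. Let $\Sigma=(\rho_{j-k})_{0\le j,k<n}$ and $N=\operatorname{diag}(1/\omega_j)$. Up to a term free of $\theta$, the log-likelihood is
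\[
\ell^{\rm lin}_\delta(\theta)=-\tfrac12y^*N^*\Sigma^{-1}Ny-\sum_j\log|\omega_j|^2 .
\]
Its limit involves the following two constants, in which $w$ is a scalar fBm and $\delta=1$:
\begin{align*}
A_H&=\sum_{k\ge1}\rho_k^*\,|\rho_k|\,\E(\bar w_k-\bar w_0)^2,\\
A_H'&=\sum_{k\ge1}\rho_k^*\int_k^{k+1}\!\!\int_0^1\nu(u-v)\,\E\big[(w_u-w_v)(\bar w_k-\bar w_0)\big]dv\,du .
\end{align*}
Both series converge, because their terms are $\lesssim k^{2H-2}$ by lemma \ref{lem:dual}.

\begin{lemma}\label{lem:const}
The entries of $\Sigma^{-1}$ satisfy $0\le\Sigma^{-1}_{jk}\le\rho^*_{j-k}$. For fixed $j-k$, they converge to $\rho^*_{j-k}>0$ as $\min(j,n-j)\to\infty$. Moreover, $0<A_H'<A_H$.
\end{lemma}

\begin{proof}
We have $\rho_0=1$, $\rho_k<0$ for $k\ne0$, and $\sum_k\rho_k=0$. So $\Sigma^{-1}$ is the Green function of the random walk with step law $(|\rho_k|)_{k\ne0}$, killed on leaving $\{0,\dots,n-1\}$. As the domain grows, it increases to the Green function on $\Z$, which is $\rho^*$. This proves the first two claims.

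We compare the two series term by term. Fix $k\ge1$. Up to an additive constant, $\E[w_v(\bar w_k-\bar w_0)]$ equals
\[
\psi(v)=\tfrac14\big(|v|^{2H}+|v-1|^{2H}-|v-k|^{2H}-|v-k-1|^{2H}\big),
\]
and $\psi(k+1-v)=-\psi(v)$. Let $q(v)=\int_k^{k+1}\nu(u-v)du$. This function is strictly increasing on $(0,1)$ and has integral $|\rho_k|$. Apart from the factor $\rho_k^*$, the $k$th terms of $A_H$ and $A_H'$ are
\[
-\big(\psi(0)+\psi(1)\big)\int_0^1q\qquad\text{and}\qquad-2\int_0^1\psi q .
\]
On $(0,1)$ we have $k-v\ge1-v$ and $k+1-v>v$. Hence $\psi<0$ and $\psi''<0$ there. The first inequality shows that $A'_H>0$. By the second, $\psi$ lies above its chord. The chord is increasing, since $\psi(1)-\psi(0)=\frac14((k+1)^{2H}-(k-1)^{2H})>0$. As $q$ is increasing too, Chebyshev's integral inequality gives $\int\psi q>\frac12(\psi(0)+\psi(1))\int q$. Thus $A_H'<A_H$.
\end{proof}

\begin{theorem}\label{thm:linear}
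Consider example \ref{ex:rot} with $\frac14<H<\frac12$, and let $\cU$ be a bounded open interval containing $0$ and $\theta_0$. Then, in probability and uniformly on $\bar\cU$,
\[
\delta^{1-2H}\big(\ell^{\rm lin}_\delta(\theta)-\ell^{\rm lin}_\delta(0)\big)\longrightarrow T\big(2A_H'\theta_0\theta-A_H\theta^2\big).
\]
Consequently, any measurable maximiser of $\ell^{\rm lin}_\delta$ over $\bar\cU$ converges in probability to $(A_H'/A_H)\theta_0$. It is inconsistent for every $\theta_0\ne0$.
\end{theorem}

\begin{proof}
We condition on the whole path $w$. Fix $\gamma\in(\frac14,H)$. In this proof, the constants in $\lesssim$ and $O(\cdot)$ may depend on the $\gamma$-H\"older norm of $w$, but not on $\delta$ or $\theta$. Note that $n\delta^{4\gamma}=o(\delta^{-2\beta})$.

Given $w$, the integral defining $Y^1+\ii Y^2$ is a Wiener integral. So $y$ is a circular complex Gaussian vector with covariance $2C$, where $C_{jk}=\ip{e^{\ii\theta_0w}\chi_j}{e^{\ii\theta_0w}\chi_k}$. By \eqref{eq:norm} and (N1), $C_{jj}=1+O(\delta^{2\gamma})$ and
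\[
C_{jk}=-\delta^{-2H}\int_{I_j}\int_{I_k}\nu(u-v)e^{\ii\theta_0(w_u-w_v)}dv\,du,\qquad j\ne k .
\]

\emph{The conditional mean.} Put $|\omega_j|^{-1}=1+\epsilon_j$, so that $\epsilon_j=O(\delta^{2\gamma})$. Put also $\Phi_{jk}=\theta_0(w_u-w_v)-\theta(\bar w_j-\bar w_k)$. Then
\begin{align}
-\E[\ell^{\rm lin}_\delta(\theta)\mid w]={}&\sum_{j,k}\Sigma^{-1}_{jk}\rho_{j-k}(1+\epsilon_j)(1+\epsilon_k)-2\sum_j\log(1+\epsilon_j)\notag\\
&+\sum_j\Sigma^{-1}_{jj}(C_{jj}-1)(1+\epsilon_j)^2\label{eq:mean}\\
&+\sum_{j\ne k}\Sigma^{-1}_{jk}(1+\epsilon_j)(1+\epsilon_k)\,\delta^{-2H}\int_{I_j}\int_{I_k}\nu(u-v)(1-\cos\Phi_{jk})\,dv\,du .\notag
\end{align}
We have $\sum_k\Sigma^{-1}_{jk}\rho_{j-k}=1$ and $\sum_k|\Sigma_{jk}^{-1}\rho_{j-k}|\lesssim1$. So the first line is $n+O(n\delta^{4\gamma})$. The second line is free of $\theta$ up to $O(n\delta^{4\gamma})$.

Multiply the third line by $\delta^{2\beta}$. The factors $1+\epsilon_j$ tend to $1$ uniformly and can be dropped. By $1-\cos x\le x^2/2$ and lemma \ref{lem:const}, the supremum over $\theta$ of the terms with $|j-k|>L$ has expectation at most a fixed constant times $\sum_{k>L}k^{2H-2}$. For each fixed lag $j-k$, we use $1-\cos x=x^2/2+O(x^4)$, lemma \ref{lem:const}, self-similarity and the ergodic theorem. It follows that the rescaled third line converges uniformly, in probability, to $T(A_H\theta^2-2A_H'\theta_0\theta)$ plus a finite constant.

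\emph{The fluctuations.} It remains to prove that
\begin{equation}\label{eq:var}
\sup_\theta\operatorname{Var}(\partial_\theta\ell_\delta^{\rm lin}\mid w)=O_P(\delta^{-2\beta}).
\end{equation}
Indeed, integrating over $\theta$ then shows that $\ell^{\rm lin}_\delta(\theta)-\ell^{\rm lin}_\delta(0)$ is uniformly within $O_P(\delta^{-\beta})$ of its conditional mean.

Since $\gamma>\beta$, multiplication by a $\gamma$-H\"older function $g$ is bounded on the elements of $\cH_0$ supported in $[0,T]$. This follows from \eqref{eq:norm} and
\[|g_u\varphi_u-g_v\varphi_v|\le|g_u||\varphi_u-\varphi_v|+|\varphi_v||g_u-g_v|,\]
with $g$ extended by constants. In particular, $C\lesssim\Sigma$ as quadratic forms. The same argument, with sums in place of integrals, applies to step functions and to bounded sequences with $|g_j-g_k|\lesssim|t_j-t_k|^\gamma$. For such a sequence, the matrix $\tilde g=\Sigma^{-1/2}\operatorname{diag}(g)\Sigma^{1/2}$ is therefore bounded in operator norm. Let $\tilde N$ and $Z$ be these matrices for $g_j=1/\omega_j$ and $g_j=\bar w_j$, and put $X=\tilde N^*\tilde N$. The variance in \eqref{eq:var} is then $\lesssim\|\partial_\theta X\|_{\rm HS}^2$.

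We have $\partial_\theta N=N\operatorname{diag}(-\ii\bar w_j+d_j)$ with real $d_j=O(\delta^{2\gamma})$. Hence
\[
\partial_\theta X=X(-\ii Z+\tilde d)+(\ii Z^*+\tilde d^*)X,\qquad
\|\partial_\theta X\|_{\rm HS}\lesssim\|Z-Z^*\|_{\rm HS}+\|X-\mathrm{Id}\|_{\rm HS}+\|\tilde d\|_{\rm HS}.
\]
We bound the three terms. First,
\[\|Z-Z^*\|_{\rm HS}^2=\sum_{j\ne k}\Sigma^{-1}_{jk}|\rho_{j-k}|(\bar w_j-\bar w_k)^2=O_P(\delta^{-2\beta}).\]
Next, $\|\tilde d\|_{\rm HS}^2=\sum_{j,k}\Sigma^{-1}_{jk}\rho_{j-k}d_jd_k\lesssim n\delta^{4\gamma}$. Finally, $X$ is positive definite and bounded, so
\[\|X-\mathrm{Id}\|_{\rm HS}^2\lesssim\tr X-n-\log\det X.\]
Here $\tr X-\log\det X$ is the expression \eqref{eq:mean} with $\theta_0=0$. It therefore equals $n+O_P(\delta^{-2\beta})$, uniformly in $\theta$. This proves \eqref{eq:var}, and with it the stated convergence.

The limit has its unique maximum at $(A'_H/A_H)\theta_0\in\cU$, and $0<A_H'/A_H<1$ by lemma \ref{lem:const}.
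\end{proof}

\begin{remark}
The proof shows where the bias comes from. Two increments are correlated mainly through their nearest ends, and the frame turns less between these ends than the piecewise linear model assumes. The fitted rate of rotation is therefore too small. The discrepancy in each correlation has relative size $\delta^H$ and disappears as $\delta\to0$. But $\delta^H$ is also the size of the effect that is being measured. The array \eqref{eq:M} uses the true covariance of the noise inside each cell, which is why the cubic likelihood has no such bias.
\end{remark}

\end{document}
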